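\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{informaltheorem}[theorem]{Informal Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Otil}{\widetilde{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sample}{\textsc{Sample}}
\newcommand{\Forest}{\textsc{GuideForest}}
\newcommand{\Regions}{\textsc{Regions}}
\newcommand{\Cover}{\textsc{Cover}}

\title{Exact Minimum Cuts in Directed Graphs in Almost-Linear Time:\\ Static and Incremental}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds an exact global minimum cut of a capacitated directed graph using polylogarithmically many maximum flow computations. For polynomially bounded integer capacities it runs in $m^{1+o(1)}$ time. The fastest earlier exact algorithm we know of, by Cen, Li, Nanongkai, Panigrahi, Quanrud and Saranurak (FOCS 2021), needs $\Otil(\min\{\sqrt n,\,n/m^{1/3}\})$ maximum flows. Almost-linear time was known for $(1+\epsilon)$-approximation.

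The method extends to graphs that undergo edge insertions. Combined with the incremental flow algorithm of Chen, Kyng, Liu, Meierhans and Probst Gutenberg (STOC 2024), it detects in $m^{1+o(1)}$ total time the first insertion after which the minimum cut reaches a given threshold. It also gives an almost-linear time algorithm for the exact arboricity of a weighted graph.

All of these results follow from a covering theorem. We compute a family of vertex sets with polylogarithmic overlap, each with a designated terminal. For any near-minimum cut, with high probability some set contains the sink side of the cut, and the sink side contains the terminal of that set. The construction runs a Bor\r{u}vka-type process twice, choosing each pointer at random from a maximum flow.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Chen, Kyng, Liu, Meierhans and Probst Gutenberg \cite{CKLMP24} showed how to monitor a directed graph through $m$ edge insertions in $m^{1+o(1)}$ total time. Their algorithms detect the moment at which a prescribed flow becomes feasible, and they maintain the strongly connected components. This approach, which builds on \cite{CKL+22,BLS23}, has since been carried over to edge deletions \cite{BCK+24} and to approximate single-source distances \cite{Liu25,CLMW26}, and it has been simplified \cite{KMPS26}.

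Strong connectivity is the first case of a more general question: how much capacity must be removed to destroy it? This is the global minimum cut problem.

\begin{definition}[Directed minimum cut]
Let $G=(V,E,u)$ be a directed graph with positive edge capacities $u$. The \emph{value} of a set $S\subseteq V$ is the total capacity of the edges that enter $S$. A \emph{global minimum cut} is a set $\emptyset\ne S\subsetneq V$ of least value.

In the \emph{incremental thresholded} problem, $G$ undergoes edge insertions and a threshold $\Lambda$ is given. After each insertion, the algorithm must say whether the global minimum cut has value at least $\Lambda$.
\end{definition}

Neither side of the cut is specified, so this is not a single flow problem. The almost-linear time flow algorithms did not settle it even for static graphs. We settle both versions, up to subpolynomial factors.

\begin{informaltheorem}
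For polynomially bounded integer capacities, there are randomized algorithms that compute an exact global minimum cut of a directed graph in $m^{1+o(1)}$ time, and that solve the incremental thresholded problem in $m^{1+o(1)}$ total time.
\end{informaltheorem}

In undirected graphs, minimum cuts have been computable in near-linear time since the work of Karger \cite{Kar00}. Progress on directed graphs has been slower. Hao and Orlin \cite{HO94} obtained $\Otil(mn)$ time, and Gabow \cite{Gab95} obtained $\Otil(\lambda m)$ time for unit capacities, where $\lambda$ is the value of the cut. Cen, Li, Nanongkai, Panigrahi, Quanrud and Saranurak \cite{CLN+21} reduced the problem to $\Otil(\min\{\sqrt n,\,n/m^{1/3}\})$ maximum flows. With current flow algorithms this takes $n^{3/2+o(1)}$ time on sparse graphs.

More recently, Jiang, Long, Saranurak and Wang \cite{JLSW25} gave almost-linear time approximations through directed expander hierarchies. Quanrud \cite{Qua25} and Mosenzon \cite{Mos25} gave $(1+\epsilon)$-approximations in $m^{1+o(1)}/\epsilon$ time. To make these exact one needs $\epsilon<1/\lambda$, so they are almost-linear only when $\lambda=m^{o(1)}$. We know of no earlier almost-linear time algorithm for the exact problem, static or incremental.

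Our algorithms are Monte Carlo. They do not handle vertex cuts or edge deletions, and we have not tried to optimize the logarithmic factors.

\subsection{Paper Organization}

Section~\ref{sec:applications} states our results, and Section~\ref{sec:overview} explains the algorithm informally. Section~\ref{sec:prelims} fixes notation and recalls the flow algorithms that we use. In Section~\ref{sec:cover} we state the covering theorem and derive it from two components, guide forests and regions. These are constructed in Sections~\ref{sec:forest} and~\ref{sec:regions}. In Section~\ref{sec:cuts} we use the covering theorem to compute minimum cuts in static and incremental graphs.

\subsection{Applications}
\label{sec:applications}

\paragraph{Application \#1: Exact directed minimum cut.}
Our main result is a reduction to maximum flow that holds for arbitrary positive capacities.

\begin{theorem}[Static minimum cut]
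\label{thm:static}
There is a randomized algorithm that, given a directed graph with $n$ vertices, $m$ edges and positive capacities, returns a global minimum cut with high probability. It performs $O(\log^8 n)$ maximum flow computations on graphs with $O(m)$ edges, and it takes $\Otil(m)$ further time. For integer capacities bounded by $m^{O(1)}$, the total time is $m^{1+o(1)}$.

The same bounds hold for finding a nonempty set of least value that avoids a given root $r$.
\end{theorem}

By Edmonds' branching theorem \cite{Edm73}, the rooted version also gives the maximum number of edge-disjoint spanning arborescences rooted at $r$.

\paragraph{Application \#2: Incremental thresholded minimum cut.}
The covering theorem turns the condition that all cuts are large into the feasibility of a single flow instance of size $\Otil(m)$. This instance can be handed to the algorithm of \cite{CKLMP24}.

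\begin{theorem}[Incremental minimum cut]
\label{thm:incremental}
Let $G$ be a directed graph on $n$ vertices that starts empty and undergoes at most $m\ge n$ edge insertions, with integer capacities bounded by $m^{O(1)}$. Let $\Lambda$ be a positive integer. There is a randomized algorithm that reports after every insertion whether the global minimum cut of $G$ has value at least $\Lambda$. It runs in total time $m^{1+o(1)}$. All its answers are correct with high probability, even if the insertions depend on earlier answers.
\end{theorem}

\paragraph{Application \#3: Minimal minimum cuts and augmentation.}
The covering theorem applies to every minimum cut, so it can also be used to list cuts.

\begin{theorem}[Minimal minimum cuts]
\label{thm:minimal}
Suppose that every vertex is reachable from $r$. Within the bounds of Theorem~\ref{thm:static}, one can list with high probability all inclusion-minimal sets among the nonempty sets of least value that avoid $r$.
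\end{theorem}

These sets are pairwise disjoint, and every minimum rooted cut contains one of them. For integer capacities, adding one unit edge from $r$ into each of them is therefore a smallest way to raise the rooted connectivity by one.

\paragraph{Application \#4: Arboricity.}
The \emph{fractional arboricity} of a loopless undirected graph with edge weights $w$ is
\[
\rho=\max_{|X|\ge2}\frac{w(E[X])}{|X|-1},
\]
where $E[X]$ is the set of edges inside $X$. Its ceiling is the arboricity. Cen, Fleischmann, Li, Li and Panigrahi \cite{CFLLP25} compute it in $\sqrt n\,m^{1+o(1)}$ time, and directed minimum cut is the bottleneck of their algorithm. The reduction to directed cuts is known \cite{Gab98,CFLLP25}, and we include it for completeness.

\begin{theorem}[Arboricity]
For positive integer weights bounded by $m^{O(1)}$, the fractional arboricity can be computed exactly in $m^{1+o(1)}$ time, with high probability.
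\end{theorem}

\begin{proof}
To test whether $\rho\le a$, use a maximum flow to split the weight of every edge between its endpoints so that no vertex receives more than $a$. If this is impossible, then by Hall's condition some $X$ has $w(E[X])>a|X|$, and so $\rho>a$.

Otherwise build a directed graph. For each edge $\{x,y\}$, the share received by $y$ becomes the capacity of $(x,y)$, and the share received by $x$ becomes the capacity of $(y,x)$. Add a root $r$, with an edge to each vertex that brings the total incoming capacity of that vertex to exactly $a$. Discard edges of capacity zero. A nonempty set $X\not\ni r$ now has value $a|X|-w(E[X])$. Hence $\rho\le a$ if and only if all these sets have value at least $a$, which Theorem~\ref{thm:static} decides.

A binary search over multiples of $1/n^2$ places $\rho$ in an interval of length $1/n^2$. Only one fraction with denominator less than $n$ lies in this interval, and we find it by trying every denominator.
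\end{proof}

\subsection{Overview}
\label{sec:overview}

Fix a root $r$. Let $\lambda$ be the least value of a nonempty set that avoids $r$, and let $S$ be an unknown set of value $\lambda$.

\paragraph{Local flows.}
Suppose that we knew a vertex $t\in S$ and a set $X\supseteq S$ avoiding $r$. A maximum flow from the outside of $X$ to $t$ would then find a minimum cut, and it would only involve edges whose head is in $X$. Our goal is a family of pairs $(X,t)$ with polylogarithmic overlap, one of which satisfies $t\in S\subseteq X$.

Cen et al.\ \cite{CLN+21} obtain such a family from the centroid decomposition of an arborescence that enters $S$ exactly once. They sample the arborescence from a nearly optimal packing, and computing this packing is the expensive step. We do not compute a packing.

\paragraph{Sampling a vertex upstream.}
Take a set $X$ that avoids $r$ and a vertex $t\in X\cap S$. Compute a maximum flow from the outside of $X$ to $t$, and return the starting vertex of a random unit of this flow. The flow has value at least $\lambda$. A unit that starts outside $S$ must enter $S$ along an edge whose head is in $X$. So the returned vertex lies outside $S$ with probability at most $h_S(X)/\lambda$, where $h_S(X)$ is the capacity of the edges that enter $S$ and have their head in $X$.

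Over \emph{disjoint} sets $X$, these probabilities add up to at most one. This is the only property of flows that the construction uses. Randomly chosen endpoints are used in a similar spirit in the local cut algorithm of \cite{FNS+20}.

\paragraph{Guide forests.}
We grow a forest in rounds, as in the algorithms of Bor\r{u}vka and of Edmonds \cite{Edm67}. In each round, the root of every tree samples a vertex upstream of its own tree and takes it as its parent. The trees are disjoint, so in expectation at most one pointer per round leads from $S$ to the outside. After $O(\log n)$ rounds we have a spanning tree $T$ in which $S$ has $O(\log n)$ connected components. The edges of $T$ need not be edges of $G$.

Trees of this kind are called guide trees in work on undirected Gomory--Hu trees \cite{AKL+22}. There, the running time is exponential in the number of crossings, which is too slow when this number is logarithmic. The two remaining steps avoid this dependence.

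\paragraph{Growing regions.}
Consider a terminal $t\in S$. It keeps a list of \emph{anchors}, which initially contains only $t$. We cut $T$ into pieces by removing separator vertices, and we let the \emph{region} of $t$ be the union of the pieces that contain its anchors. The terminal repeatedly samples a vertex upstream of its region and adds it as an anchor.

Assume that no separator lies in $S$. Until the region holds the heads of nearly all the capacity entering $S$, each new anchor has a noticeable chance of landing in a new component of $S$. There are only $O(\log n)$ components. So after polylogarithmically many steps, the region usually holds nearly all of this capacity.

Many terminals do this at once, and their anchors may concentrate in one part of the tree. We therefore choose the separators anew in each step, so that every piece contains few anchors. This bounds the overlap of the regions. If a separator does fall into $S$, it becomes a terminal of the next level. Each level has at most half as many terminals as the previous one.

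\paragraph{Completing a region.}
The region of $t$ may still miss parts of $S$. Such parts can send very little capacity back into the region, so sampling upstream will not find them, yet they affect the exact value of the cut.

We let these parts find the region instead. Almost no capacity enters them from outside $S$. We keep a random subset of the regions, much as terminals are subsampled for isolating cuts \cite{LP20}. With inverse polylogarithmic probability, the region of $t$ is the only one kept that meets $S$. We then grow a second guide forest whose trees are rooted in the kept regions. This time the expected number of pointers that leave $S$ is less than one over \emph{all} rounds together. With constant probability no pointer leaves $S$, and then all of $S$ attaches to the region of $t$.

\paragraph{Edge insertions.}
The argument tolerates cuts whose value exceeds $\lambda$ by a factor $1+1/O(\log n)$. Insertions only increase the values of cuts. So one family of pairs remains useful until the minimum cut has grown by this factor, and we need only polylogarithmically many families in total.

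\section{Preliminaries}
\label{sec:prelims}

\paragraph{General notation.}
We write $\Otil(\cdot)$ to hide factors polylogarithmic in $m$. An event holds \emph{with high probability} if it fails with probability at most $n^{-c}$, where $c$ is any desired constant.

\paragraph{Graphs and cuts.}
Let $G=(V,E,u)$ be a directed graph with $n\ge2$ vertices, $m$ edges, positive capacities and a root $r$. Parallel edges are allowed. A \emph{rooted cut} is a nonempty set $S\subseteq V\setminus\{r\}$. We write $\partial S$ for the set of edges with tail outside $S$ and head in $S$, so the value of $S$ is $u(\partial S)$. The least value of a rooted cut is $\lambda$. For $X\subseteq V$, define
\[
\vol(X)=|\{(a,b)\in E: b\in X\}|,
\qquad
h_S(X)=\sum_{(a,b)\in\partial S,\ b\in X}u(a,b).
\]
Both functions are additive over disjoint sets. Moreover, $\vol(V)=m$ and $h_S(V)=u(\partial S)$.

In Sections~\ref{sec:cover}--\ref{sec:regions} we assume that every vertex is reachable from $r$. Thus $\lambda>0$ and $m\ge n-1$.

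\paragraph{Parameters.}
We fix
\begin{equation}
\label{eq:params}
L=\lceil\log_2 n\rceil,\qquad
\tau=\frac1{8L},\qquad
k=8L,\qquad
J=\frac{16k}{\tau},\qquad
B=2J^2.
\end{equation}
So $J=O(\log^2 n)$ and $B=O(\log^4 n)$. A rooted cut is \emph{near-minimum} if its value is at most $(1+\tau)\lambda$.

\paragraph{Local instances.}
Let $t\in X\subseteq V\setminus\{r\}$. The \emph{local instance} $G\langle X,t\rangle$ is the following maximum flow instance. Keep the edges whose head is in $X$ and whose tail is not $t$. Identify all vertices outside $X$ into a source, without merging parallel edges, and let $t$ be the sink. The instance has at most $\vol(X)$ edges. We denote its maximum flow value by $\lambda(X,t)$. The max-flow min-cut theorem gives the following.

\begin{fact}
\label{fact:local}
We have $\lambda(X,t)=\min\{u(\partial Y):t\in Y\subseteq X\}\ge\lambda$. There is a unique inclusion-minimal minimizer $Y$, and it can be read off from a maximum flow in linear time.
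\end{fact}

Several local instances can be solved by one maximum flow computation: take disjoint copies, identify their sources, and identify their sinks. We call a maximum flow computation on $O(m)$ edges a \emph{flow call}. Local instances on pairwise disjoint sets need one flow call. If every vertex lies in at most $B$ of the sets, then $O(B)$ flow calls suffice.

\paragraph{Flow algorithms.}
We use two known results. The second is the zero-cost case of the thresholded minimum-cost flow theorem of \cite{CKLMP24}. The algorithm of \cite{KMPS26} could be used in its place.

\begin{theorem}[\cite{CKL+22,BCK+23}]
\label{thm:maxflow}
A maximum flow in a directed graph with $M$ edges and integer capacities bounded by $M^{O(1)}$ can be computed deterministically in $M^{1+o(1)}$ time.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.4]{CKLMP24}}]
\label{thm:incflow}
Consider a directed graph that undergoes edge insertions and never has more than $M$ edges, together with fixed vertex demands. Let the capacities and demands be integers bounded by $M^{O(1)}$. There is a deterministic algorithm that reports the first moment at which the demands can be routed within the capacities. Its total time is $M^{1+o(1)}$.
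\end{theorem}

\paragraph{Trees and trials.}
For an undirected tree $T$ on $V$, we write $T[S]$ for the forest induced on $S$. We need two elementary lemmas.

\begin{lemma}[Tree separators]
\label{lem:separator}
Let the vertices of a tree have nonnegative weights with sum $N$. In linear time one can find at most $N/B$ vertices whose removal leaves components of weight at most $B$.
\end{lemma}

\begin{proof}
Root the tree and process it from the leaves upward. Whenever the part of the subtree of $v$ that is still attached to $v$ has weight greater than $B$, select $v$ and detach this part. Each selection detaches weight greater than $B$, and every remaining component has weight at most $B$.
\end{proof}

\begin{lemma}[Adaptive trials]
\label{lem:trials}
Suppose that a process performs trials, each of which succeeds with probability at least $\tau$ conditioned on the past. The probability that at least $J/4$ trials take place and at most $k$ of them succeed is at most $e^{-9L}$.
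\end{lemma}

\begin{proof}
If the process stops early, extend it with independent trials of success probability $\tau$. The number of successes in the first $J/4$ trials dominates a binomial variable with mean $J\tau/4=4k$. By the Chernoff bound, this variable is at most $k$ with probability at most $\exp(-(3/4)^2\cdot4k/2)=e^{-9L}$.
\end{proof}

\section{Covering Near-Minimum Cuts}
\label{sec:cover}

In this section we prove the covering theorem, assuming the two components built in Sections~\ref{sec:forest} and~\ref{sec:regions}.

\begin{definition}[Layers]
A \emph{layer} is a collection of pairs $(Y,t)$ with $t\in Y\subseteq V\setminus\{r\}$, in which the sets $Y$ are pairwise disjoint. A pair $(Y,t)$ \emph{captures} a rooted cut $S$ if $t\in S\subseteq Y$.
\end{definition}

\begin{theorem}[Covering theorem]
\label{thm:cover}
There is a randomized algorithm $\Cover(G,r)$ that outputs $O(\log^6 n)$ layers, using $O(\log^7 n)$ flow calls and $\Otil(m)$ further time. For every fixed near-minimum cut $S$, with probability at least $1/2$, some pair in some layer captures $S$.
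\end{theorem}

\paragraph{Guide forests.}
The first component attaches every vertex to a prescribed set of roots, and it rarely follows a pointer out of a cut.

\begin{theorem}[Guide forest]
\label{thm:forest}
Let $r\in W\subseteq V$. There is a randomized algorithm $\Forest(W)$ that assigns a parent $p(v)\in V$ to every $v\notin W$, so that the parent pointers form a forest whose roots are the vertices of $W$. For every fixed rooted cut $S$,
\[
\mathbb{E}\,\bigl|\{v\in S\setminus W: p(v)\notin S\}\bigr|
\;\le\; L\cdot\frac{h_S(V\setminus W)}{\lambda}.
\]
The algorithm uses $L$ flow calls and $\Otil(m)$ further time.
\end{theorem}

\paragraph{Regions.}
The second component takes a tree in which $S$ has few components. It finds a region that holds the heads of most of the capacity entering $S$.

\begin{definition}[Configuration]
\label{def:config}
Let $T$ be a tree on $V$. A \emph{configuration} for $T$ consists of the following.
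\begin{itemize}
\item A set $Z\subseteq V\setminus\{r\}$ of \emph{separators}. The components of $T$ after removing $Z\cup\{r\}$ are called \emph{pieces}.
\item A set of \emph{terminals}, disjoint from $Z\cup\{r\}$.
\item For each terminal $t$, a \emph{region} $X_t\ni t$ that is a union of pieces. Every piece is contained in at most $B$ regions.
\end{itemize}
The configuration \emph{fits} a rooted cut $S$ if $S\cap Z=\emptyset$ and some terminal $t\in S$ satisfies $h_S(X_t)\ge(1-\tau)\lambda$.
\end{definition}

\begin{theorem}[Regions]
\label{thm:regions}
Given a tree $T$ on $V$, there is a randomized algorithm $\Regions(T)$ that outputs a list of $LJ$ configurations. For every fixed rooted cut $S$ such that $T[S]$ has at most $k$ components, with probability at least $0.99$, at least $3J/4$ of the configurations fit $S$. The algorithm uses $O(LJB)$ flow calls and $\Otil(m)$ further time.
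\end{theorem}

\paragraph{Algorithm.}
The algorithm $\Cover(G,r)$ first calls $\Forest(\{r\})$. The resulting pointers form a tree $T$ on $V$. It then calls $\Regions(T)$. Finally, it runs the following \emph{completion step} $R=16kBL$ times independently. Each run produces one layer.

\begin{enumerate}
\item Choose one of the $LJ$ configurations uniformly at random.
\item Select each of its terminals independently with probability $q=1/(2kB)$. Let $W$ be the union of $\{r\}$ and the regions of the selected terminals.
\item Assign every piece contained in $W$ to one selected terminal whose region contains it.
\item Call $\Forest(W)$. For each selected terminal $t$, let $Y_t$ be the set of vertices whose root in this forest lies in a piece assigned to $t$.
\item Output the pairs $(Y_t,t)$ for which $t\in Y_t$.
\end{enumerate}

The sets $Y_t$ are disjoint, because every vertex has one root and every piece is assigned at most once. They avoid $r$, because $r$ is its own root and lies in no piece. So the output is a layer.

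\paragraph{Correctness.}
We first analyze one completion step.

\begin{lemma}
\label{lem:completion}
Let $S$ be a near-minimum cut such that $T[S]$ has at most $k$ components. Suppose that Step~1 chooses a configuration that fits $S$. Then the resulting layer captures $S$ with probability at least $3q/8$.
\end{lemma}

\begin{proof}
Let $t\in S$ be a terminal with $h_S(X_t)\ge(1-\tau)\lambda$. The set $S$ avoids $Z\cup\{r\}$, so each component of $T[S]$ lies inside one piece. Hence at most $k$ pieces meet $S$, and at most $kB$ terminals have a region that meets $S$.

Consider the event that $t$ is selected and that no other terminal whose region meets $S$ is selected. It has probability at least $q(1-kBq)=q/2$. Condition on an outcome of Step~2 in this event. Every piece that is contained in $W$ and meets $S$ is then assigned to $t$.

Since $X_t\subseteq W$ and $S$ is near-minimum,
\[
h_S(V\setminus W)\;\le\;u(\partial S)-h_S(X_t)\;\le\;(1+\tau)\lambda-(1-\tau)\lambda\;=\;2\tau\lambda .
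\]
By Theorem~\ref{thm:forest}, the expected number of vertices of $S\setminus W$ whose new parent is outside $S$ is at most $2\tau L=1/4$. By Markov's inequality, with probability at least $3/4$ there is no such vertex.

In that case, following the new pointers from any vertex of $S$ stays in $S$ and ends at a root in $S\cap W$. This root lies in a piece that is contained in $W$ and meets $S$, so the piece is assigned to $t$. Thus $S\subseteq Y_t$. In particular $t\in Y_t$, so the pair $(Y_t,t)$ is output, and it captures $S$. The overall probability is at least $(q/2)(3/4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Fix a near-minimum cut $S$. Since $r\notin S$, every component of $T[S]$ contains exactly one vertex whose parent is outside $S$. By Theorem~\ref{thm:forest}, the expected number of components is at most $(1+\tau)L\le2L$. So with probability at least $3/4$ there are at most $k=8L$ components. Condition on such a tree $T$.

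By Theorem~\ref{thm:regions}, with probability at least $0.99$, at least a $3/(4L)$ fraction of the configurations fit $S$. Condition on such a list of configurations. By Lemma~\ref{lem:completion}, each completion step captures $S$ with probability at least
\[
\frac{3}{4L}\cdot\frac{3q}{8}\;=\;\frac{9}{64\,kBL}\;\ge\;\frac{2}{R}.
\]
The $R$ steps are independent, so all of them fail with probability at most $e^{-2}$. In total, $S$ is captured with probability at least $0.75\cdot0.99\cdot(1-e^{-2})>1/2$.

The algorithm outputs $R=O(\log^6 n)$ layers. It makes $L+O(LJB)+RL=O(\log^7 n)$ flow calls. Apart from these calls, each completion step takes $\Otil(m)$ time.
\end{proof}

\section{Guide Forests}
\label{sec:forest}

In this section we introduce the sampling primitive and prove Theorem~\ref{thm:forest}.

\subsection{Sampling from a Local Flow}

\begin{definition}[Upstream sample]
Let $t\in X\subseteq V\setminus\{r\}$. The procedure $\Sample(X,t)$ computes any maximum flow $f$ in $G\langle X,t\rangle$. It chooses an edge $e$ leaving the source with probability $f(e)/\lambda(X,t)$, and it returns the tail that $e$ has in $G$.
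\end{definition}

No edge enters the source, and $\lambda(X,t)\ge\lambda>0$, so these probabilities are well defined and sum to one. The returned vertex is always outside $X$.

\begin{lemma}
\label{lem:sample}
If $S$ is a rooted cut and $t\in S\cap X$, then
\[
\Pr[\Sample(X,t)\notin S]\;\le\;\frac{h_S(X)}{\lambda}.
\]
\end{lemma}

\begin{proof}
Decompose $f$ into source-to-sink paths and cycles. The cycles avoid the source. So the flow on an edge $e$ leaving the source equals the total weight of the paths that begin with $e$.

Each of these paths corresponds to a path of $G$ that ends at $t$ and whose edges all have their heads in $X$. If it starts outside $S$, then it uses an edge of $\partial S$, because $t\in S$. Thus the paths that start outside $S$ have total weight at most $h_S(X)$. The claim follows after dividing by $\lambda(X,t)\ge\lambda$.
\end{proof}

\subsection{Growing the Forest}

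\paragraph{Algorithm.}
The algorithm $\Forest(W)$ starts without pointers, so every vertex is a tree by itself. Vertices of $W$ never receive a parent. We call a tree \emph{open} if its root is not in $W$. An open tree thus contains no vertex of $W$. The algorithm performs $L$ rounds of the following form.

\begin{enumerate}
\item For each open tree, with vertex set $X$ and root $t$, draw $y_t=\Sample(X,t)$.
\item Form a directed graph $D$ whose nodes are the open trees. The tree rooted at $t$ has an edge to the tree containing $y_t$, provided that the latter is open. Mark one tree on each directed cycle of $D$.
\item For the root $t$ of each unmarked open tree, set $p(t)=y_t$.
\end{enumerate}

\paragraph{Correctness.}
We first check that the process ends with the required forest.

\begin{claim}
\label{clm:halving}
After each round the pointers form a forest, and the number of open trees has at least halved.
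\end{claim}

\begin{proof}
A cycle of pointers would have to use new pointers. It would therefore give a cycle in $D$ without a marked tree, which is impossible. So the pointers form a forest.

The open trees after the round are exactly those whose root is the root of a marked tree. Every node of $D$ has at most one outgoing edge, so the cycles of $D$ are disjoint. Each has at least two nodes, since $y_t$ lies outside the tree of $t$. Hence at most half of the open trees are marked.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
There are at most $n-1<2^L$ open trees at the start. By Claim~\ref{clm:halving}, none remains after $L$ rounds.

Fix a round and condition on the earlier ones. The open trees are disjoint subsets of $V\setminus W$. By Lemma~\ref{lem:sample}, the expected number of their roots $t\in S$ with $y_t\notin S$ is at most
\[
\sum_{\text{open trees }X}\frac{h_S(X)}{\lambda}\;\le\;\frac{h_S(V\setminus W)}{\lambda}.
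\]
Every pointer is a sample $y_t$ from some round. Summing over the $L$ rounds gives the stated bound.

The local instances of one round are on disjoint sets, so they need one flow call. The rest of the round takes $\Otil(m)$ time.
\end{proof}

\section{Growing Regions with Small Overlap}
\label{sec:regions}

In this section we prove Theorem~\ref{thm:regions}.

\paragraph{Algorithm.}
The algorithm $\Regions(T)$ works in levels $i=0,\dots,L-1$. Level $i$ has a set $A_i\subseteq V\setminus\{r\}$, and $A_0=V\setminus\{r\}$. At the start of level $i$, every $t\in A_i$ gets a new list of \emph{anchors} that contains only $t$. The level then performs the following steps for $j=1,\dots,J$.

\begin{enumerate}
\item Give each vertex a weight equal to the number of times it occurs in the lists of this level. Apply Lemma~\ref{lem:separator} to $T$ with these weights. Let $Z_{i,j}$ be the resulting set, with $r$ removed if it is present.
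\item Output the configuration with separators $Z_{i,j}$ and terminals $A_i\setminus Z_{i,j}$. The region $X_t$ of a terminal $t$ is the union of the pieces that contain an anchor of $t$.
\item For every terminal $t$ of this configuration, append $\Sample(X_t,t)$ to the list of $t$.
\end{enumerate}

At the end of the level, set $A_{i+1}=Z_{i,1}\cup\dots\cup Z_{i,J}$. The separators are chosen from scratch in each step, so a region may shrink from one step to the next. Anchors are never removed during a level.

\paragraph{Correctness.}
We begin with the guarantees that hold for every outcome of the samples.

\begin{claim}
\label{clm:levels}
Every output satisfies Definition~\ref{def:config}. Moreover, $|A_{i+1}|\le|A_i|/2$ for every level $i$, and $A_L=\emptyset$.
\end{claim}

\begin{proof}
A terminal $t$ is one of its own anchors and lies in a piece, so $t\in X_t$. Each piece has weight at most $B$. It therefore contains anchors of at most $B$ terminals, and it lies in at most $B$ regions.

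When the separators are chosen, each list has at most $J$ entries. So $|Z_{i,j}|\le J|A_i|/B$ by Lemma~\ref{lem:separator}, and
\[
|A_{i+1}|\;\le\;\frac{J^2|A_i|}{B}\;=\;\frac{|A_i|}{2}.
\]
Finally, $|A_L|\le(n-1)/2^L<1$.
\end{proof}

Now fix a rooted cut $S$ such that $T[S]$ has at most $k$ components. Suppose that a level $i$ begins with $S\cap A_i\ne\emptyset$. Let $t$ be the first vertex of $S\cap A_i$ in some fixed order of $V$. We call step $j$ of this level \emph{deficient} if
\[
S\cap Z_{i,j}=\emptyset\qquad\text{and}\qquad h_S(X_t)<(1-\tau)\lambda .
\]
The first condition ensures that $t$ is a terminal in this step, so $X_t$ is defined. Whether a step is deficient is determined before its samples are drawn.

\begin{lemma}
\label{lem:deficient}
Condition on everything that happens before level $i$, and suppose that $S\cap A_i\neq\emptyset$. The probability that level $i$ has at least $J/4$ deficient steps is at most $e^{-9L}$.
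\end{lemma}

\begin{proof}
Regard each deficient step as a trial, which succeeds if the new anchor of $t$ lies in $S$. By Lemma~\ref{lem:sample}, a trial succeeds with conditional probability at least $1-h_S(X_t)/\lambda>\tau$.

In a deficient step, $S$ avoids $Z_{i,j}\cup\{r\}$, so every component of $T[S]$ lies inside one piece. Hence $X_t$ contains every component of $T[S]$ that already has an anchor of $t$. The new anchor lies outside $X_t$. So a successful trial puts an anchor of $t$ into a component that had none.

It follows that at most $k$ trials succeed during the level. Lemma~\ref{lem:trials} gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regions}]
We apply Lemma~\ref{lem:deficient} and take a union bound over the levels. With probability at least $1-Le^{-9L}\ge0.99$, every level $i$ with $S\cap A_i\ne\emptyset$ has fewer than $J/4$ deficient steps. Assume that this holds.

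The set $S$ meets $A_0$, and it does not meet $A_L=\emptyset$. So there is a level $i$ with $S\cap A_i\ne\emptyset$ and $S\cap A_{i+1}=\emptyset$. In this level, $S$ avoids $Z_{i,j}$ for every $j$. Therefore each of its steps that is not deficient outputs a configuration that fits $S$. There are at least $3J/4$ such steps.

There are $LJ$ steps in total. In each, every vertex lies in at most $B$ regions, so the samples need $O(B)$ flow calls. Computing the separators, the pieces and the local instances takes $\Otil(m)$ time per step.
\end{proof}

\section{Minimum Cuts from Covers}
\label{sec:cuts}

It suffices to treat rooted cuts. Indeed, fix any root $r$. If a set $S\subsetneq V$ contains $r$, then its complement is a rooted cut of the same value in the reversed graph. So the global minimum cut value is the smaller of the rooted values of $G$ and of its reverse.

\subsection{Static Graphs}

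\begin{proof}[Proof of Theorem~\ref{thm:static}]
If some vertices are not reachable from $r$, they form a rooted cut of value zero, and we return it. Otherwise, run $\Cover(G,r)$ independently $O(\log n)$ times. Solve $G\langle Y,t\rangle$ for every pair that is output, using one flow call per layer, and return the best cut found.

Every candidate is a rooted cut, so its value is at least $\lambda$. Fix a minimum rooted cut $S$. By Theorem~\ref{thm:cover}, with high probability some pair $(Y,t)$ captures $S$. Then $\lambda(Y,t)\le u(\partial S)=\lambda$ by Fact~\ref{fact:local}, so the returned cut is minimum.

We make $O(\log^8 n)$ flow calls in total. They use only the capacities of $G$. For polynomially bounded integer capacities, Theorem~\ref{thm:maxflow} performs each of them in $m^{1+o(1)}$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
Suppose that two minimum rooted cuts intersect. Their union and intersection are rooted cuts, so by submodularity both are minimum. Hence the inclusion-minimal minimum cuts are pairwise disjoint, and there are fewer than $n$ of them. With high probability, $O(\log n)$ runs of $\Cover$ capture all of them, and in particular reveal $\lambda$.

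For each pair $(Y,t)$ with $\lambda(Y,t)=\lambda$, take the minimal minimizer from Fact~\ref{fact:local} as a candidate. Suppose that the pair captures an inclusion-minimal minimum cut $S$. Then its candidate is a minimum cut contained in $S$, and so it equals $S$. Thus all the desired sets are candidates.

Scan the candidates in order of increasing size, and keep each one that is disjoint from all sets kept so far. We claim by induction that exactly the minimal sets are kept, once each. A minimal set is disjoint from all other minimal sets, so its first occurrence is kept. A candidate that is not minimal contains a smaller minimal set, which has already been kept, so it is discarded. The candidates have total size $\Otil(n)$, so the scan takes $\Otil(n)$ time.
\end{proof}

\subsection{Incremental Graphs}

We now prove Theorem~\ref{thm:incremental}. We run the algorithm below on $G$ and on its reverse, and we answer yes once both runs have finished. We may assume that $\Lambda\le m^{O(1)}$, since otherwise the threshold is never reached.

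\paragraph{Algorithm.}
Define the thresholds
\[
\Lambda_0=1,\qquad
\Lambda_i=\min\bigl\{\Lambda,\ \lfloor(1+\tau)\Lambda_{i-1}\rfloor+1\bigr\}.
\]
They reach $\Lambda$ after $O(\tau^{-1}\log m)=O(\log^2 m)$ steps. We use one phase per threshold, and the run finishes at the end of the first phase $i$ with $\Lambda_i=\Lambda$.

Phase $0$ ends when all vertices are reachable from $r$. We detect this in $O(m)$ total time by extending a graph search after each insertion. Phase $i\ge1$ starts when phase $i-1$ ends, and it proceeds as follows.

\begin{enumerate}
\item Run $\Cover$ independently $O(\log m)$ times on the current graph. Let $\mathcal F_i$ be the collection of all pairs that are output. It remains fixed during the phase.
\item Form a graph $H_i$ from disjoint copies of the instances $G\langle Y,t\rangle$ with $(Y,t)\in\mathcal F_i$, by identifying their sources. Give every sink demand $\Lambda_i$, and give the source supply $|\mathcal F_i|\Lambda_i$. Start the algorithm of Theorem~\ref{thm:incflow} on $H_i$.
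\item When an edge $(a,b)$ is inserted into $G$, insert it into the copy of every $G\langle Y,t\rangle$ with $b\in Y$ and $a\ne t$. In that copy, its tail is the source if $a\notin Y$.
\item End the phase as soon as the demands of $H_i$ can be routed. This may happen before any further insertion.
\end{enumerate}

The copies share only the source, and no edge enters the source. So the demands can be routed if and only if $\lambda(Y,t)\ge\Lambda_i$ in the current graph for every $(Y,t)\in\mathcal F_i$.

\paragraph{Correctness.}
First fix the sequence of insertions in advance. Let $\sigma_i$ be the first time at which the minimum rooted cut has value at least $\Lambda_i$, or $\infty$ if there is no such time. Phase $0$ ends at time $\sigma_0$, because the capacities are integers.

\begin{lemma}
\label{lem:phase}
Suppose that phase $i\ge1$ starts at time $\sigma_{i-1}$. Except with probability $m^{-c}$, for any desired constant $c$, it ends at time $\sigma_i$, or never ends if $\sigma_i=\infty$.
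\end{lemma}

\begin{proof}
At time $\sigma_i$, Fact~\ref{fact:local} shows that every local instance has value at least $\Lambda_i$. So the phase does not last longer. If $\sigma_i=\sigma_{i-1}$, we are done.

Otherwise, let $\sigma$ be the last time before $\sigma_i$, or the end of the sequence if $\sigma_i=\infty$. Fix a minimum rooted cut $S$ of the graph at time $\sigma$. This choice depends only on the sequence of insertions. Values of cuts are integers and never decrease. So throughout the interval from $\sigma_{i-1}$ to $\sigma$,
\[
u(\partial S)\;\le\;\Lambda_i-1\;\le\;(1+\tau)\Lambda_{i-1}.
\]
At time $\sigma_{i-1}$ we have $\lambda\ge\Lambda_{i-1}$, so $S$ is near-minimum in the graph on which $\Cover$ is run. By Theorem~\ref{thm:cover}, except with probability $m^{-c}$, some $(Y,t)\in\mathcal F_i$ captures $S$.

For this pair, $\lambda(Y,t)\le u(\partial S)<\Lambda_i$ up to and including time $\sigma$. Hence the phase does not end before $\sigma_i$.
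\end{proof}

\paragraph{Runtime analysis.}
The collection $\mathcal F_i$ consists of $O(\log^7 m)$ layers. Each vertex therefore lies in $O(\log^7 m)$ of its sets, and each edge of $G$ has at most that many copies in $H_i$. So $H_i$ never has more than $\Otil(m)$ edges, and its capacities and demands are polynomially bounded. By Theorems~\ref{thm:maxflow}, \ref{thm:incflow} and~\ref{thm:cover}, a phase takes $m^{1+o(1)}$ time, whatever the outcome of the random choices.

\begin{proof}[Proof of Theorem~\ref{thm:incremental}]
There are $O(\log^2 m)$ phases, so the total time is $m^{1+o(1)}$. For a fixed sequence of insertions, Lemma~\ref{lem:phase} and a union bound show that with high probability all phases end at the correct times. All answers are then correct.

Now let an adversary choose the insertions after seeing earlier answers, and fix its own random choices. The correct answers are determined by the insertions. So up to the first wrong answer, the adversary produces one fixed sequence, namely the one it would produce if all answers were correct. The error bound for that sequence applies.
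\end{proof}

\begin{thebibliography}{CKLMP24}

\bibitem[AKL+22]{AKL+22}
A.~Abboud, R.~Krauthgamer, J.~Li, D.~Panigrahi, T.~Saranurak, and O.~Trabelsi.
Breaking the cubic barrier for all-pairs max-flow: Gomory--Hu tree in nearly quadratic time.
FOCS 2022.

\bibitem[BCK+23]{BCK+23}
J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford.
A deterministic almost-linear time algorithm for minimum-cost flow.
FOCS 2023.

\bibitem[BCK+24]{BCK+24}
J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans, M.~Probst Gutenberg, and S.~Sachdeva.
Almost-linear time algorithms for decremental graphs: Min-cost flow and more via duality.
FOCS 2024. arXiv:2407.10830.

\bibitem[BLS23]{BLS23}
J.~van den Brand, Y.~P. Liu, and A.~Sidford.
Dynamic maxflow via dynamic interior point methods.
STOC 2023.

\bibitem[CFLLP25]{CFLLP25}
R.~Cen, H.~Fleischmann, G.~Z. Li, J.~Li, and D.~Panigrahi.
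Fast algorithms for graph arboricity and related problems.
FOCS 2025.

\bibitem[CKL+22]{CKL+22}
L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva.
Maximum flow and minimum-cost flow in almost-linear time.
FOCS 2022.

\bibitem[CKLMP24]{CKLMP24}
L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans, and M.~Probst Gutenberg.
Almost-linear time algorithms for incremental graphs: Cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow.
STOC 2024. arXiv:2311.18295.

\bibitem[CLMW26]{CLMW26}
B.~Cui, H.~Li, X.~Miao, and H.~Wang.
Partially dynamic single-source shortest paths in almost-linear time.
arXiv:2610.07468, 2026.

\bibitem[CLN+21]{CLN+21}
R.~Cen, J.~Li, D.~Nanongkai, D.~Panigrahi, K.~Quanrud, and T.~Saranurak.
Minimum cuts in directed graphs via partial sparsification.
FOCS 2021.

\bibitem[Edm67]{Edm67}
J.~Edmonds.
Optimum branchings.
\emph{Journal of Research of the National Bureau of Standards}, 71B, 1967.

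\bibitem[Edm73]{Edm73}
J.~Edmonds.
Edge-disjoint branchings.
In \emph{Combinatorial Algorithms}, 1973.

\bibitem[FNS+20]{FNS+20}
S.~Forster, D.~Nanongkai, T.~Saranurak, L.~Yang, and S.~Yingchareonthawornchai.
Computing and testing small connectivity in near-linear time and queries via fast local cut algorithms.
SODA 2020.

\bibitem[Gab95]{Gab95}
H.~N. Gabow.
A matroid approach to finding edge connectivity and packing arborescences.
\emph{Journal of Computer and System Sciences}, 50(2), 1995.

\bibitem[Gab98]{Gab98}
H.~N. Gabow.
Algorithms for graphic polymatroids and parametric $s$-sets.
\emph{Journal of Algorithms}, 26(1), 1998.

\bibitem[HO94]{HO94}
J.~Hao and J.~B. Orlin.
A faster algorithm for finding the minimum cut in a directed graph.
\emph{Journal of Algorithms}, 17(3), 1994.

\bibitem[JLSW25]{JLSW25}
Y.~Jiang, Y.~Long, T.~Saranurak, and B.~Wang.
Approximating directed minimum cut and arborescence packing via directed expander hierarchies.
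Preprint, 2025.

\bibitem[Kar00]{Kar00}
D.~R. Karger.
Minimum cuts in near-linear time.
\emph{Journal of the ACM}, 47(1), 2000.

\bibitem[KMPS26]{KMPS26}
R.~Kyng, S.~Meierhans, M.~Probst Gutenberg, and A.~Sulser.
A simpler and faster min-cost flow solver via min-ratio cycles from distance oracles.
arXiv:2609.23852, 2026.

\bibitem[Liu25]{Liu25}
Y.~P. Liu.
Incremental shortest paths in almost linear time via a modified interior point method.
arXiv:2506.19207, 2025.

\bibitem[LP20]{LP20}
J.~Li and D.~Panigrahi.
Deterministic min-cut in poly-logarithmic max-flows.
FOCS 2020.

\bibitem[Mos25]{Mos25}
R.~Mosenzon.
Almost-optimal approximation algorithms for global minimum cut in directed graphs.
Preprint, 2025.

\bibitem[Qua25]{Qua25}
K.~Quanrud.
Approximating directed connectivity in almost-linear time.
Preprint, 2025.

\end{thebibliography}

\end{document}
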